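# Relations between values of multivariate Mahler functions: singular points and unequal growth rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adamczewski and Faverjon proved that every algebraic relation between values of one-variable Mahler functions at an algebraic point is the specialization of a relation between the functions and their iterates. We extend this theorem to any number of variables, over $\mathbb C$ and over $\mathbb C_p$. The best multivariate result so far requires the point to be regular and the transformation to have a positive Perron–Frobenius eigenvector. We remove both hypotheses.

## 1. Introduction

Let $\mathbf C$ be $\mathbb C$ or $\mathbb C_p$, and fix an embedding $\overline{\mathbb Q}\subset\mathbf C$. A matrix $T\in M_n(\mathbb N)$ acts on $z=(z_1,\dots,z_n)$ by $(Tz)_i=\prod_j z_j^{T_{ij}}$. Thus $(Tz)^\mu=z^{\mu T}$ for row vectors $\mu\in\mathbb Z^n$. Put $\sigma f(z)=f(Tz)$.

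An *$M_T$-function* is a series $f\in\overline{\mathbb Q}[[z]]$, convergent near $0$, whose iterates $\sigma^jf$ span a finite-dimensional space over $\overline{\mathbb Q}(z)$. Let $\alpha\in(\overline{\mathbb Q}^*)^n$ and $\alpha_k=T^k\alpha$. We always assume:

**(H)** No eigenvalue of $T$ is zero or a root of unity, and $\alpha_k\to0$.

For such $T$, convergence of $f$ is automatic [Br]. The functional equation continues $f$ to a meromorphic germ at $\alpha$ (see §6). We say that $f$ is *defined at* $\alpha$ if this germ is a power series in $z-\alpha$.

The point $\alpha$ is *$T$-independent* if there is no $\mu\ne0$ such that $\alpha_k^\mu=1$ for all $k$ in an infinite arithmetic progression.

### Previous results

The following results are over $\mathbb C$.

For $n=1$, Adamczewski and Faverjon [AF1, Théorème 1.1 $(\mathrm M_q)$] proved that if $f_1,\dots,f_r$ are defined at $\alpha$, then every homogeneous algebraic relation between the $f_i(\alpha)$ is the specialization of a homogeneous relation between the $\sigma^jf_i$. They have since treated one-variable functions at several points [AF3].

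For $n\ge2$, the best result I know is the lifting theorem of Adamczewski and Faverjon [AF2, Theorem 3.3], as strengthened by Brechler [Br]. It says that homogeneous relations between the $f_i(\alpha)$ lift to homogeneous relations over $\overline{\mathbb Q}[z]$ between the $f_i$. It assumes (H), $T$-independence, and two further conditions.

**(P)** $T$ has an eigenvector with positive coordinates for its spectral radius.

**(R)** The column $F=(f_i)$ satisfies $F=A\,\sigma F$, where the rational matrix $A$ is defined and invertible at every $\alpha_k$.

Brechler also proves a descent theorem at such regular points.

Condition (P) forces all coordinates of $\alpha_k$ to tend to $0$ at comparable rates. It excludes $(z_1^2,z_2^3)$ and $(z_1^2,z_1^2z_2^2)$. The purity theorem of [AF2] allows different rates, but only for systems in disjoint sets of variables.

### New results

Let $w_i(k)$ be the $i$-th row sum of $T^k$. By Lemma 1, $\rho_i=\lim w_i(k)^{1/k}$ exists and exceeds $1$.

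**Definition.** The point $\alpha$ is *$T$-free* if the following holds. Let $\theta_1<\dots<\theta_p$ be among the $\rho_i$, and let $a_1,\dots,a_p$ be positive integers with $\theta_1^{a_1}=\dots=\theta_p^{a_p}$. Let $\mu_j\in\mathbb Z^n$ be supported on $\{i:\rho_i\le\theta_j\}$. If $\prod_j(\alpha_{a_jk})^{\mu_j}=1$ for all $k\ge0$, then all the $\mu_j$ are zero.

The case $p=1$ is exactly $T$-independence. Under (H), $\alpha$ is $T$-free in each of these situations:

1. $\alpha$ is $T$-independent, and any two $\rho_i$ are equal or multiplicatively independent. This includes every pair allowed in the lifting theorem above, because (P) makes all the $\rho_i$ equal.
2. The coordinates of $\alpha$ are multiplicatively independent, with no further condition on $T$ (see Lemma 2).
3. $T$ is diagonal with pairwise multiplicatively independent entries, with no further condition on $\alpha$. (Take absolute values to see that case 1 applies.)

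**Theorem A.** *Assume (H), and let $\alpha$ be $T$-free. Let $f_1,\dots,f_r$ be $M_T$-functions defined at $\alpha$. There are integers $m,k_0$ such that the following holds for every $k\ge k_0$.*

*A homogeneous $P\in\overline{\mathbb Q}[X_1,\dots,X_r]$ of degree $d\ge1$ satisfies $P(f_1(\alpha),\dots,f_r(\alpha))=0$ if and only if there is an identity*

$$c(z)\,P(f_1(z),\dots,f_r(z))=R\Big(z,\big(f_i(T^jz)\big)_{1\le i\le r,\ k\le j<k+m}\Big).\tag{1}$$

*Here $c$ and $R(z,(X_{i,j}))$ are polynomials over $\overline{\mathbb Q}$, $R$ is homogeneous of degree $d$ in the $X_{i,j}$, $c(\alpha)=1$, and $R(\alpha,\cdot)=0$.*

Thus $cP-R$ is a homogeneous relation between the $\sigma^jf_i$ that specializes to $P$ at $\alpha$. The case $n=1$, $\mathbf C=\mathbb C$ gives part $(\mathrm M_q)$ of the main theorem of [AF1]. We do not treat its part (E), on $E$-functions. Inhomogeneous relations are covered by adjoining the function $1$.

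The main step is the following theorem.

**Theorem B.** *Assume (H), and let $\alpha$ be $T$-free. If finitely many $M_T$-functions are linearly independent over $\overline{\mathbb Q}(z)$, then their values at $\alpha_k$ are linearly independent over $\overline{\mathbb Q}$ for every large $k$.*

**Corollary C.** *Keep the hypotheses of Theorem A.*

*(a) (Lifting without (P).) If (R) holds, every homogeneous relation between the $f_i(\alpha)$ is the specialization of a homogeneous relation over $\overline{\mathbb Q}[z]$ between the $f_i$ alone.*

*(b) (Descent without (P) or (R).) Let $K\subset\overline{\mathbb Q}$ be a field containing the coordinates of $\alpha$ and the coefficients of the $f_i$. Then the ideal of relations between the $f_i(\alpha)$ is generated by polynomials over $K$. In particular, each $f_i(\alpha)$ lies in $K$ or is transcendental.*

*(c) (Independence of the place.) Suppose that $\alpha_k\to0$ also for a second embedding of $\overline{\mathbb Q}$, complex or $p$-adic. Then the $f_i$ are defined at $\alpha$ for that embedding, and their values there satisfy exactly the same algebraic relations.*

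In §7 we show that Theorem A fails at every point that is not $T$-independent. So, when any two $\rho_i$ are equal or multiplicatively independent, our hypothesis on $\alpha$ is necessary and sufficient. For other matrices $T$-independence can be insufficient, and we do not claim that freeness is necessary.

### Method and tools

We factor a solution into pieces, one for each growth rate. Each piece is a power series in the variables of that rate, with coefficients rational in the slower variables. We then give each piece its own copy of the variables and iterate the copies at different speeds. Singular points are handled by a local argument (Lemma 11).

Iterating *separate* systems at different speeds is an idea of Nishioka [Ni], developed in [AF2]. The ideal and the dimension count in §4 adapt the approach of Kubota, of Loxton and van der Poorten, and of [AF2]. Lemma 7 is in the spirit of Masser's vanishing theorem [Ma].

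No earlier lifting theorem is used. Besides standard algebra and Liouville's inequality, we use the Skolem–Mahler–Lech theorem, van der Waerden's theorem, and these two results.

**(U)** The zeros of a nonzero polynomial in a finitely generated subgroup of $(\overline{\mathbb Q}^*)^N$ lie in finitely many sets $\{z^\mu=c\}$ with $\mu\ne0$ [La].

**(Z)** Over $\overline{\mathbb Q}$, the branch locus of a finite cover of $\mathbb G_m^N$ by a normal variety is empty or a hypersurface. Every connected finite étale cover of $\mathbb G_m^N$ is dominated by a map $z\mapsto(z_1^r,\dots,z_N^r)$ [SGA1, X and XII].

## 2. Orbits

Let $h$ be the absolute logarithmic Weil height on affine space, and $\|\cdot\|$ the maximum norm. A sequence of points is *generic* if each nonzero polynomial over $\overline{\mathbb Q}$ vanishes at only finitely many of its terms.

**Lemma 1.** *(a) As $k\to\infty$, we have $w_i(k)\asymp k^{\kappa_i}\rho_i^k$ with $\kappa_i\in\mathbb N$ and $\rho_i>1$. The $i$-th coordinate $\xi$ of $\alpha_k$ satisfies $h(\xi)\ll w_i(k)$ and $-\log|\xi|\asymp w_i(k)$.*

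*List the distinct functions $k^{\kappa_i}\rho_i^k$ as $H_j(k)=k^{\delta_j}\gamma_j^k$, $1\le j\le s$, with $H_j=o(H_{j+1})$. Say that $z_i$ has level $j$ if $w_i\asymp H_j$.*

*(b) The monomial $\sigma z_i$ involves only variables of level at most that of $z_i$.*

*(c) Let $(t)$ be the ideal generated by the variables of level $s$. Then $\sigma(t)\subset(t)$, and $\sigma^e(t)\subset(t)^2$ for some $e$.*

*Proof.* No row of $T$ is zero, so $w_i(k)\le w_i(k+1)\ll w_i(k)$. Hence $w_i(k)\asymp\|(w_i(k),\dots,w_i(k+n-1))\|$. These vectors form an orbit of an invertible companion matrix, so its Jordan form gives $w_i(k)\asymp k^{\kappa_i}\rho_i^k$.

The height bound is clear. Starting from an iterate of $\alpha$ of norm less than $1$ gives $-\log|\xi|\asymp w_i(k)$. In particular $\omega(e):=\min_iw_i(e)\to\infty$. Moreover,

$$\omega(e)\,w_i(k)\le w_i(k+e)=\sum_j(T^e)_{ij}\,w_j(k).\tag{2}$$

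The inequality gives $\rho_i>1$, and the equality with $e=1$ gives (b).

Thus $T$ is block triangular with nonsingular diagonal blocks, so $\sigma(t)\subset(t)$. For $z_i$ of level $s$, divide (2) by $H_s(k)$ and let $k\to\infty$. This shows that the degree of $\sigma^ez_i$ in the variables of level $s$ is $\gg\omega(e)$, which proves (c). ∎

By (b), $T$ induces a transformation of the variables of level at most $j$. Together with the projection $\alpha^{[j]}$ of $\alpha$, this transformation again satisfies (H), with the same functions $w_i$.

**Lemma 2.** *Let $\mu_1,\dots,\mu_p\in\mathbb Z^n$, with $\mu_1\ne0$, and let $0<\varepsilon<1$. If $m_1\to\infty$ and $0\le m_j\le(1-\varepsilon)m_1$ for $j>1$, then $\|\sum_j\mu_jT^{m_j}\|\to\infty$.*

*Proof.* The minimal polynomial of $\mu_1$ under $T$ is monic with integer coefficients. By (H) and Kronecker's theorem it has a complex root $\lambda$ with $|\lambda|>1$. Project onto the generalized $\lambda$-eigenspace. The first term has norm $\gg|\lambda|^{m_1}$, and the others have norm $O(m_1^n|\lambda|^{(1-\varepsilon)m_1})$. ∎

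This proves freeness in case 2 of the introduction. There one has $\sum_j\mu_jT^{a_jk}=0$ for all $k$, with $a_1>\dots>a_p$.

Let $\ell(\mu)$ be the image of $\alpha^\mu$ in $\overline{\mathbb Q}^*\otimes\mathbb Q$, written additively. The coordinates of $\alpha$ generate a group with finite torsion. So the identity in the definition of freeness can be replaced by $\sum_j\ell(\mu_jT^{a_jk})=0$.

**Lemma 3.** *If $\alpha$ is $T$-independent, then $(\alpha_k)$ is generic.*

*Proof.* Otherwise (U) gives $\mu\neq0$ such that the linear recurrence sequence $\ell(\mu T^k)$ takes some value infinitely often. By Skolem–Mahler–Lech it is constant on a progression $b+a\mathbb N$. Then $\nu=\mu T^b(T^a-I)$ is nonzero and $\ell(\nu T^{ak})=0$ for all $k$, a contradiction. ∎

**Lemma 4.** *Let $\alpha$ be $T$-free. There is a sequence of tuples $\mathbf k=(k_1,\dots,k_s)$, with all $k_j\to\infty$ and $H_1(k_1)\asymp\dots\asymp H_s(k_s)$, along which the points*

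$$\beta(\mathbf k)=\big(\alpha^{[1]}_{k_1},\dots,\alpha^{[s]}_{k_s}\big)$$

*form a generic sequence.*

*Proof.* For large real $\tau$, put $k_j(\tau)=\lfloor(\tau-\delta_j\log\tau)/\log\gamma_j\rfloor$. Then $H_j(k_j(\tau))\asymp e^\tau$, so the ratios of these $s$ numbers are bounded by some $B$. Let $\mathcal K$ be the set of tuples of positive integers with $H_i(k_i)\le3BH_j(k_j)$ for all $i,j$.

It suffices to show that $\beta(\mathcal K)$ is Zariski dense. Indeed, enumerate the nonzero polynomials as $P_1,P_2,\dots$, and choose the $l$-th tuple so that $P_1\cdots P_l$ does not vanish at $\beta(\mathbf k)$. Each tuple is then chosen finitely often, so all $k_j\to\infty$.

Suppose that $\beta(\mathcal K)$ is not dense. By (U), each $\mathbf k\in\mathcal K$ satisfies one of finitely many equations

$$\sum_j\ell(\mu_jT^{k_j})=c,\tag{3}$$

where $\mu_j$ is supported on the levels $\le j$ and the $\mu_j$ are not all zero. By van der Waerden's theorem, choose $W$ such that every colouring of $\{0,\dots,W\}$ by these equations contains a monochromatic progression of length $ns+1$.

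For any $\varepsilon>0$, Dirichlet's theorem gives positive integers $a_j$ with $|a_i\log\gamma_i-a_j\log\gamma_j|<\varepsilon$ for all $i,j$. Fix $\varepsilon<(\log2)/W$ small enough that:

- (i) $\gamma_i^{a_i}=\gamma_j^{a_j}$ whenever $\gamma_i,\gamma_j$ are multiplicatively dependent;
- (ii) otherwise, $a_ih(\lambda)\ne a_jh(\lambda')$ for all eigenvalues $\lambda,\lambda'$ of $T$.

Condition (i) holds for small $\varepsilon$ because $\mathbb Z\log\gamma_i+\mathbb Z\log\gamma_j$ is then discrete. As for (ii), the eigenvalues have positive height, so an equality would put $r=a_i/a_j$ in a fixed finite set of rationals. For each such $r$ it would give $\varepsilon>|r\log\gamma_i-\log\gamma_j|>0$.

For large $\tau$, the tuples $\mathbf k(\tau)+u\mathbf a$ with $0\le u\le W$ belong to $\mathcal K$. Hence there are $\mathbf k=\mathbf k(\tau)+u_0\mathbf a$, an integer $b\ge1$, and one equation (3) such that

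$$\sum_j\ell(\mu_jT^{k_j+uba_j})-c=0\qquad(0\le u\le ns).$$

The left side satisfies a linear recurrence of order $ns+1$ in $u$, so it vanishes for all $u\ge0$.

Group its terms according to the multiplicative dependence classes of the $\gamma_j$. The characteristic roots of the $j$-th term are among the $\lambda^{ba_j}$. None equals $1$, and by (ii) different classes have no common root. So the sum over each class vanishes identically. By (i), Lemma 1(b) and freeness,

$$\sum_{j:\ \gamma_j=\theta}\mu_jT^{k_j}=0\qquad\text{for every }\theta.$$

Choose $\theta$ such that $J=\{j:\gamma_j=\theta,\ \mu_j\ne0\}$ is nonempty, and let $j'=\max J$. Then $\sum_{j\in J}\mu_jT^{k_j-k_{j'}}=0$, so $|J|\ge2$. The $a_j$ with $j\in J$ are equal, whence

$$k_j-k_{j'}=(\delta_{j'}-\delta_j)\frac{\log\tau}{\log\theta}+O(1).$$

The $\delta_j$ with $j\in J$ are distinct, and there are only finitely many equations (3). For large $\tau$ this contradicts Lemma 2. ∎

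## 3. Formal solutions

In this section the variables are split as $(x,t)$, where $x$ may be empty. Let $\sigma$ be any monomial substitution whose matrix has no eigenvalue equal to zero or to a root of unity. Assume that $\sigma x$ involves only $x$ and that $\sigma(t)\subset(t)$. Put

$$E=\overline{\mathbb Q}(x,t),\qquad \mathcal R=\overline{\mathbb Q}(x)[[t]],\qquad L=\operatorname{Frac}\mathcal R,$$

and fix algebraic closures $\overline E\subset\overline L$. The map $\sigma$ extends to an endomorphism of $L$.

**Lemma 5.** *Let the column $G$ be a basis of a finite-dimensional $\sigma$-stable $E$-subspace of $L$.*

*(a) The column $\sigma G$ is also a basis, so $G=A\,\sigma G$ with $A$ invertible over $E$.*

*(b) The entries of $G$ are linearly independent over $\overline E$.*

For ordinary power series, (b) also follows from Brechler's regularity theorem [Br]. We need it in the larger field $L$.

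*Proof.* (a) Let $\mathbb G$ be the torus with coordinates $z=(x,t)$, and $S:\mathbb G\to\mathbb G$ the isogeny defining $\sigma$. The finite group $\ker S$ acts on $L$ by $z\mapsto\zeta z$. It fixes $\sigma L$, and it is the Galois group of $E/\sigma E$. By Galois descent, the $E$-linear relations between the entries of $\sigma G$ are spanned by relations over $\sigma E$. These come from relations between the entries of $G$, so they are zero.

(b) We first show that *a finite extension $E'\subset L$ of $E$ with $E'=E\cdot\sigma E'$ equals $E$.*

The map $E\otimes_{\sigma,E}E'\to E'$, $a\otimes y\mapsto a\,\sigma y$, is surjective, hence bijective by dimension. Since $S$ is étale, the normalization of $\mathbb G$ in $E'$ is therefore isomorphic to its own pullback by $S$. So its branch locus $Z$ satisfies $S^{-1}Z=Z$.

If $Z$ is nonempty, then by (Z) it has a reduced equation $P$, and $\sigma P=cz^\nu P$. The matrix of $\sigma$ then permutes the finitely many differences of exponents of $P$. No eigenvalue is a root of unity, so these differences vanish. Thus $P$ is a monomial, which is absurd.

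Hence the cover is étale. By (Z) and Kummer theory, $E'$ is generated by elements $y\in L$ with $y^r=z^\mu$. The lexicographically lowest term of $y$ with respect to $t$ is an element of $E$ with the same $r$-th power. So $y\in E$, and $E'=E$.

Now let $E_1$ be the algebraic closure of $E$ in $L$. In characteristic zero, $L$ and $\overline E$ are linearly disjoint over $E_1$. It therefore suffices to show that the space $N$ of rows $y$ over $E_1$ with $yG=0$ is zero.

Let $Y$ be the reduced echelon basis matrix of $N$, and let $E'$ be generated over $E$ by its entries. We have $\sigma(Y)A^{-1}G=0$. By dimension, $\sigma Y$ is the reduced echelon basis matrix of $NA$. The spaces $N$ and $NA$ have the same field of definition over $E$, so $E'=E\cdot\sigma E'$. Hence $Y$ has entries in $E$, and $N=0$. ∎

**Lemma 6.** *Suppose that $\sigma^e(t)\subset(t)^2$. Let $\mathbb Q(x)\subset\Bbbk\subset\Bbbk'$ be fields to which $\sigma$ extends compatibly. Let $G\in\Bbbk'[[t]]^m$ satisfy $G=A\,\sigma G$, with $A$ over $\Bbbk(t)$. Then the $\Bbbk$-span $U$ of the coefficients of $G$ is finite-dimensional and $\sigma$-stable.*

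*Proof.* Let $0\ne d\in\Bbbk[t]$ have order $r$, and let $g\in\Bbbk'[[t]]$. Then the coefficients of $g$ of degree $\le N$ lie in the $\Bbbk$-span of those of $dg$ of degree $\le N+r$. Indeed, let $\lambda$ be a $\Bbbk$-linear form killing the latter, applied coefficientwise. Then $d\,\lambda(g)$ has order $>N+r$, so $\lambda(g)$ has order $>N$.

Let $U_N$ be spanned by the coefficients of $G$ of degree $\le N$. Iterating the system gives $dG=P\,\sigma^eG$, with $d\neq0$ and $P$ over $\Bbbk[t]$. Therefore

$$U_N\subset\Bbbk\cdot\sigma^e\big(U_{\lfloor(N+r)/2\rfloor}\big).$$

By induction, $\dim U_N\le\dim U_r$ for all $N$, so $U$ is finite-dimensional. The original system similarly gives $U\subset\Bbbk\cdot\sigma U$, and equality follows by dimension. ∎

## 4. A linear independence criterion

No functional equation is used in this section. Let $K$ be a number field, and let $\beta_l=(x_l,t_l)$ be a generic sequence of points over $K$. Assume that there are reals $\eta_l\to\infty$ with

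$$h(x_l)=o(\eta_l),\qquad h(t_l)=O(\eta_l),\qquad\|t_l\|\le e^{-\eta_l}.\tag{4}$$

Sequences are considered only for large $l$. We identify a rational function with its sequence of values at the $\beta_l$. For a sequence $b$ of numbers or vectors over $\mathbf C$, put

$$v(b)=\liminf_{l\to\infty}\frac{-\log\|b_l\|}{\eta_l}.$$

By (4) and Liouville's inequality, $v=0$ on $\overline{\mathbb Q}(x)^*$ and $v>-\infty$ on $E$. Also $v\ge M$ on $(t)^M\overline{\mathbb Q}(x)[t]$.

For $G\in\mathcal R$, let $G_{<M}$ be its truncation to degrees less than $M$ in $t$. Write $g\sim G$ if $v(g-G_{<M})\to\infty$ as $M\to\infty$. Comparing two truncations shows that then $v(g-G_{<M})\ge M$ for every $M\ge0$. The relation $\sim$ is compatible with sums and products. It is preserved on passing to a subsequence, or on replacing $\eta_l$ by a comparable sequence satisfying (4).

Let $y_l\in K^m$ have height $O(\eta_l)$. Let $P\in K(x)[t,Y]$ have degree $\le N$ in $t$ and $\le D$ in $Y$. Then

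$$h(P(\beta_l,y_l))\le Nh(t_l)+Dh(y_l)+o(\eta_l).$$

If these values are nonzero for large $l$, Liouville's inequality gives

$$\limsup_l\frac{-\log|P(\beta_l,y_l)|}{\eta_l}\le C_0(N+D),\tag{5}$$

with $C_0$ independent of $P,N,D$. Let $p\ge1$ be the number of variables $t$, and put $\mathcal R_K=K(x)[[t]]$.

**Lemma 7.** *If $0\ne\Delta\in\mathcal R_K$, there is $M_0$ such that $v(\Delta_{<M})<M_0$ for all $M\ge M_0$.*

*Proof.* It suffices to find $M_0$ with $v(\Delta_{<M_0})<M_0$. Suppose instead that $v(\Delta_{<M})\ge M$ for all $M$. If $\Delta$ has order $r$, then for $M>r$ the $K(x)$-space $\mathcal R_K/((\Delta)+(t)^M)$ has dimension

$$\binom{M-1+p}{p}-\binom{M-r-1+p}{p}=O(M^{p-1}).$$

Fix an integer $\lambda>C_0$ and put $M=\lambda N$. For large $N$, some nonzero $P\in K(x)[t]$ of degree $\le N$ lies in $(\Delta)+(t)^M$. Then $v(P)\ge\lambda N$. This contradicts (5), since $(\beta_l)$ is generic. ∎

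**Proposition 8.** *Let $G\in\mathcal R_K^m$ have entries linearly independent over $\overline E$, and let $g\sim G$. There is no sequence of nonzero rows $y_l\in K^m$ with $h(y_l)=O(\eta_l)$ and $y_lg_l=0$ for all large $l$.*

*Proof.* Suppose that there is one. Divide $y_l$ by a largest coordinate, pass to a subsequence and renumber. We may thus assume that $y_{l,1}=1$ and $\|y_l\|=1$. Put $E_K=K(x,t)$ and $L_K=\operatorname{Frac}\mathcal R_K$.

*The ideal of the sequence.* To each subsequence attach the ideal of those $P\in E_K[Y]$ that vanish at all but finitely many of its points $(\beta_l,y_l)$. By noetherianity, pass to a subsequence whose ideal $\mathfrak p$ is maximal among these ideals. Then every $P\notin\mathfrak p$ is nonzero at $(\beta_l,y_l)$ for all large $l$. In particular $\mathfrak p$ is prime. It contains $Y_1-1$.

Put $\mathcal A=E_K[Y]/\mathfrak p$ and $\Lambda=\sum Y_iG_i$. The ring $\overline L\otimes_{E_K}\mathcal A$ is reduced. Each irreducible component of its spectrum is defined over $\overline E$, so it has an $\overline E$-point $y$. Since $y_1=1$, the hypothesis on $G$ gives $\Lambda(y)\ne0$. Hence $\Lambda$ lies in no minimal prime, and it is not a zero divisor in $L_K\otimes\mathcal A$.

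*Reduction modulo $\Lambda$.* Let $\mathcal A_D$ be the image of the polynomials of degree $\le D$, and let $\varphi(D)=\dim_{E_K}\mathcal A_D$. For large $D$, this is a nonzero polynomial in $D$. Fix an integer $\lambda>C_0$, and then fix $D$ such that

$$\varphi:=\varphi(D)>\lambda^p\psi,\qquad\text{where }\psi:=\varphi(D)-\varphi(D-1).$$

Choose monomials $e_1,\dots,e_\varphi$ of degree $\le D$ forming a basis of $\mathcal A_D$. The space $(L_K\otimes\mathcal A_D)/\Lambda(L_K\otimes\mathcal A_{D-1})$ has dimension $\psi$, and we may assume that $e_1,\dots,e_\psi$ span it.

Let $\mathfrak J\subset\mathcal R_K[Y]$ be the ideal generated by $\Lambda$ and $\mathfrak p\cap K(x)[t,Y]$. Clearing denominators gives $\Delta\ne0$ and $c_{ij}$ in $\mathcal R_K$ with

$$\Delta e_i\equiv\sum_{j\le\psi}c_{ij}e_j\pmod{\mathfrak J}\qquad(1\le i\le\varphi).$$

Every $J\in\mathfrak J$ satisfies $v\big(J_{<M}(\beta_l,y_l)\big)\ge M$ for all $M$. This holds for $\Lambda$ because $g\sim G$ and $y_lg_l=0$. It holds for the other generators because they vanish on the sequence. It passes to $\mathfrak J$ because $\|y_l\|=1$.

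*The auxiliary polynomial.* Put $M=\lambda N$. We have

$$\varphi\binom{N+p}{p}>\psi\binom{M-1+p}{p}.$$

So there are $P_1,\dots,P_\varphi\in K(x)[t]$ of degree $\le N$, not all zero, with $\sum_iP_ic_{ij}\in(t)^M$ for every $j$. Put $P=\sum P_ie_i$. Then $P\notin\mathfrak p$ and $\Delta P\in\mathfrak J+(t)^M$. By Lemma 7, applied to our subsequence, and by (5), for large $N$ we get

$$\lambda N\le v\big(\Delta_{<M}(\beta_l)\,P(\beta_l,y_l)\big)\le M_0+C_0(N+D).$$

As $D$ and $M_0$ do not depend on $N$, this is impossible. ∎

## 5. Proof of Theorem B

Return to $T$ and $\alpha$. Let $t$ be the variables of level $s$, and $x$ the others. By Lemmas 1 and 3, §3 applies, and §4 applies to $\alpha_k=(x_k,t_k)$ with $\eta_k$ a small constant multiple of $H_s(k)$. Let $\sigma$ act on sequences by the shift. This agrees with its action on $E$.

The next two lemmas use only (H) and the genericity of the orbit. They therefore also apply to the variables of level $\le j$. We write $E_j$ and $\mathcal R_j$ for the corresponding field and ring, with the variables of level $j$ in the role of $t$.

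We do not need elements of $\mathcal R$ to converge. The following lemma gives them values along the orbit.

**Lemma 9.** *Let $A\in\mathrm{GL}_m(E)$.*

*(a) There is $C$ such that every sequence $y$ with $y=A\,\sigma y$ and $v(y)>C$ is eventually zero.*

*(b) If $G\in\mathcal R^m$ satisfies $G=A\,\sigma G$, there is a sequence $g$ with $g=A\,\sigma g$ and $g\sim G$.*

*Proof.* Put $\Pi_{k,l}=A(\alpha_k)\cdots A(\alpha_{l-1})$. Since $\sum_{k<l}\eta_k\ll\eta_l$, its operator norm is at most $e^{C\eta_l}$ for $l\ge k$ and $k$ large. For (a), let $l\to\infty$ in $y_k=\Pi_{k,l}y_l$.

For (b), put $\epsilon=G_{<M}-A\,\sigma(G_{<M})$. If $d$ is a common denominator of $A$, then $d\epsilon$ has entries in $(t)^M\overline{\mathbb Q}(x)[t]$. So $v(\epsilon)\ge M-C'$, with $C'$ independent of $M$. For large $M$, define

$$g^{(M)}_k=G_{<M}(\alpha_k)-\sum_{l\ge k}\Pi_{k,l}\,\epsilon(\alpha_l).$$

The sequence $\eta_l$ increases and $\sum e^{-\eta_l}<\infty$. Hence the series converges and

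$$v\big(g^{(M)}-G_{<M}\big)\ge M-C-C'-2.$$

By construction $g^{(M)}=A\,\sigma g^{(M)}$. By (a), any two of these sequences with $M$ large eventually coincide. This gives the required $g$. ∎

**Lemma 10 (factorization).** *Let $F$ be a column of $M_T$-functions forming a basis of a nonzero $\sigma$-stable $E$-space. For $1\le j\le s$ there are:*

- *a column $G_j$ over $\mathcal R_j$, with entries linearly independent over $E_j$, such that $G_j=A_j\,\sigma G_j$ for an invertible matrix $A_j$ over $E_j$;*
- *a sequence $g_j$ such that $g_j=A_j\,\sigma g_j$, and $g_j\sim G_j$ on the scale $H_j$.*

*Moreover, there is a matrix $\Omega$ over $E$, with linearly independent rows, such that for large $k$*

$$F(\alpha_k)=\Omega(\alpha_k)\,(g_{s,k}\otimes\dots\otimes g_{1,k}).$$

*Proof.* We use induction on $s$. Lemma 5(a), applied with all the variables in the role of $t$, gives $F=A\,\sigma F$.

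Expand $F$ in powers of $t$, and apply Lemma 6 with $\Bbbk=\overline{\mathbb Q}(x)$ and $\Bbbk'=\operatorname{Frac}\overline{\mathbb Q}[[x]]$. Choose a basis $u$ of the resulting space among the coefficients of $F$. Its entries are convergent Mahler functions of $x$, and Lemma 5(a) gives $u=\Gamma\sigma u$ with $\Gamma$ invertible over $\overline{\mathbb Q}(x)$. If $s=1$, simply take $u=\Gamma=1$.

We can write $F=Bu$ with $B$ a matrix over $\mathcal R$. Then $B\Gamma\,\sigma u=A\,\sigma(B)\,\sigma u$. The entries of $\sigma u$ are linearly independent over $\overline{\mathbb Q}(x)$, hence over $\mathcal R$ by comparing coefficients in $t$. Therefore

$$B=A\,\sigma(B)\,\Gamma^{-1}.\tag{6}$$

So the entries of $B$ span a $\sigma$-stable $E$-space. Choose a basis $G=G_s$ among them. Lemmas 5(a) and 9(b) give $A_s$ and $g=g_s$.

Write $B=\sum_iG^{(i)}B_i$, where the $G^{(i)}$ are the entries of $G$ and the $B_i$ are matrices over $E$. Put $b=\sum_ig^{(i)}B_i$. Substitute $\sigma G=A_s^{-1}G$ in (6) and compare the coefficients of the independent entries of $G$. The resulting identities over $E$ show that $b=A\,\sigma(b)\,\Gamma^{-1}$. If $d$ is a common denominator of the $B_i$, then $db\sim dB$. Since $v(1/d)>-\infty$, it follows that $b\sim B$.

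The sequence $y_k=F(\alpha_k)-b_ku(x_k)$ satisfies $y=A\,\sigma y$. For each $M$, the convergence of $F$ gives

$$F(\alpha_k)=B_{<M}(\alpha_k)\,u(x_k)+O(\|t_k\|^M).$$

As $u(x_k)$ is bounded, $v(y)=\infty$. By Lemma 9(a), $y$ is eventually zero. Thus, with $\Omega'=(B_1\,|\,B_2\,|\cdots)$,

$$F(\alpha_k)=\Omega'(\alpha_k)\,\big(g_k\otimes u(x_k)\big).$$

The formal identity $F=\Omega'(G\otimes u)$ and the independence of the entries of $F$ show that the rows of $\Omega'$ are independent. If $s=1$, we are done. Otherwise the induction hypothesis for $u$ gives a matrix $\Omega''$, and we take $\Omega=\Omega'(I\otimes\Omega'')$. ∎

*Proof of Theorem B.* Adding some iterates, complete the given functions to a basis $F$ of a $\sigma$-stable space. Apply Lemma 10. Take $k$ so large that, from $k$ on, all its identities hold, $\Omega$ is defined and has full row rank along the orbit, and the $A_j$ are defined and invertible there. This is possible by Lemma 3.

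A nontrivial $\overline{\mathbb Q}$-linear relation between the entries of $F(\alpha_k)$ would give an algebraic row $\tau\ne0$ with $\tau\bigotimes_jg_{j,k}=0$. For the tuples $\mathbf k$ of Lemma 4 with all $k_j\ge k$, put

$$y(\mathbf k)=\tau\bigotimes_j\Big(A_j(\alpha^{[j]}_k)\cdots A_j(\alpha^{[j]}_{k_j-1})\Big).$$

Then

$$y(\mathbf k)\neq0,\qquad y(\mathbf k)\bigotimes_jg_{j,k_j}=0,\qquad h(y(\mathbf k))\ll\sum_jH_j(k_j).\tag{7}$$

Now give each $G_j$ its own copy $(x^{[j]},t^{[j]})$ of the variables of level $\le j$, where $t^{[j]}$ has level $j$. Put $\tilde x=(x^{[j]})_j$, $\tilde t=(t^{[j]})_j$, and

$$\tilde G=\bigotimes_jG_j(x^{[j]},t^{[j]}).$$

We check the hypotheses of Proposition 8.

*Independence.* The natural map $\bigotimes_{\overline{\mathbb Q}}\mathcal R_j\to\overline{\mathbb Q}(\tilde x)[[\tilde t]]$ is injective, because the sets of variables are disjoint. For each $j$, the products of a monomial and an entry of $G_j$ are independent over $\overline{\mathbb Q}$. So the entries of $\tilde G$ are independent over $\overline{\mathbb Q}(\tilde x,\tilde t)$. They satisfy the system with matrix $\bigotimes A_j$, for the direct sum of the truncated transformations. By Lemma 5(b), they are independent over the algebraic closure of $\overline{\mathbb Q}(\tilde x,\tilde t)$.

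*Field of definition.* Let $K$ be a number field over which $\alpha$, $\tau$ and the $A_j$ are defined. Apply Lemma 6 to $G_j$, with $\Bbbk=K(x^{[j]})$ and $\Bbbk'=\overline{\mathbb Q}(x^{[j]})$. After a finite extension of $K$, the entries of $\tilde G$ lie in $K(\tilde x)[[\tilde t]]$.

*The points.* The sequence $\beta(\mathbf k)$ is generic. Let $\eta$ be a small constant multiple of $\min_jH_j(k_j)$. Then (4) holds by Lemma 1, since $H_{j-1}(k_j)=o(H_j(k_j))$ and all the $H_j(k_j)$ are comparable. Finally, $\bigotimes_jg_{j,k_j}\sim\tilde G$ along this sequence.

So (7) contradicts Proposition 8. ∎

## 6. Singular points

We first make the continuation to $\alpha$ precise. Let $f$ lie in a $\sigma$-stable $E$-space having a basis $F$ of $M_T$-functions. By Lemma 5(a), $f=a\cdot\sigma^kF$ for a unique row $a$ over $E$. For large $k$, the column $F(T^kz)$ is analytic near $\alpha$, and the germ of $f$ is $a(z)F(T^kz)$.

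This germ does not depend on the choices, and taking germs is an $E$-algebra homomorphism. Indeed, any polynomial identity over $\overline{\mathbb Q}[z]$ between finitely many convergent series holds on a $T$-stable polydisc, so it can be composed with $T^k$ near $\alpha$. Over $\mathbb C$ this is the usual meromorphic continuation.

Let $\mathcal O\subset E$ be the local ring of $\overline{\mathbb Q}[z]$ at $\alpha$, and $\mathfrak m$ its maximal ideal.

**Lemma 11.** *Let $\phi_1,\dots,\phi_N\in\mathbf C[[z-\alpha]]$ have constant terms that are linearly independent over $\overline{\mathbb Q}$. If $a_i\in E$ and $g=\sum a_i\phi_i$ lies in $\mathbf C[[z-\alpha]]$, then all $a_i\in\mathcal O$. If moreover $g(\alpha)=0$, then all $a_i\in\mathfrak m$.*

*Proof.* Write $a_i=p_i/d$ with polynomials $p_i,d$. Choose $\overline{\mathbb Q}$-linear maps $\lambda_j:\mathbf C\to\overline{\mathbb Q}$ such that $(\lambda_j(\phi_i(\alpha)))_{i,j}$ is the identity matrix. Apply them coefficientwise to $dg=\sum p_i\phi_i$. This gives

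$$d\,\lambda_j(g)=\sum_ip_i\,\lambda_j(\phi_i).$$

The matrix $(\lambda_j(\phi_i))$ is invertible over $\widehat{\mathcal O}=\overline{\mathbb Q}[[z-\alpha]]$. Hence $p_i\in d\widehat{\mathcal O}\cap\mathcal O=d\mathcal O$, by faithful flatness of completion. The last assertion follows by evaluating at $\alpha$. ∎

*Proof of Theorem A.* For large $j$, the functions $\sigma^jf_i$ are defined at $\alpha$. So (1) implies the relation between the values.

Conversely, choose $m\geq1$ such that the $\sigma^jf_i$ with $j<m$ span a $\sigma$-stable $E$-space. Their monomials of degree $d$ span a $\sigma$-stable space $V_d$. Choose a basis $\Phi_d$ among these monomials. Then $\sigma^k\Phi_d$ is also a basis. By Theorem B, for $k\ge k(d)$ its values at $\alpha$ are linearly independent over $\overline{\mathbb Q}$. Lemma 11 gives:

$(*)$ For $k\ge k(d)$, an element of $V_d$ defined at $\alpha$ has coordinates in $\mathcal O$ on the basis $\sigma^k\Phi_d$. If it vanishes at $\alpha$, these coordinates lie in $\mathfrak m$.

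Let $P_1,\dots,P_u$ be homogeneous generators of the ideal generated by the homogeneous relations between the $f_i(\alpha)$. Take $k_0$ at least $k(1)$ and all the $k(\deg P_l)$.

Write a homogeneous relation as $P=\sum S_lP_l$, with the $S_l$ homogeneous. Apply $(*)$ to each $P_l(f_1,\dots,f_r)$, and to each $f_i$ occurring in $S_l(f_1,\dots,f_r)$. This expresses $P(f_1,\dots,f_r)$ as a form of degree $d$ in the $\sigma^jf_i$, $k\le j<k+m$, with coefficients in $\mathfrak m$. Clearing a denominator $c$ with $c(\alpha)=1$ gives (1). ∎

*Proof of Corollary C.* (a) Let $\Phi$ be the column of all monomials of degree $d$ in the $f_i$, and write the relation as $\tau\Phi(\alpha)=0$. By (R), $\Phi=B_k\,\sigma^k\Phi$ with $B_k$ invertible over $\mathcal O$.

Choose a maximal $E$-independent subcolumn $\Psi=S\Phi$, with $S$ a constant matrix, and write $\Phi=W\Psi$ with $W$ over $E$. For large $k$, the matrix $W$ is defined at $\alpha_k$, and Theorem B gives $\tau B_k(\alpha)W(\alpha_k)=0$. The identity

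$$\big(\tau-\tau B_k\,\sigma^k(W)\,S\,B_k^{-1}\big)\Phi=0$$

has coefficients in $\mathcal O$ and specializes to the given relation. Now clear denominators.

(b) Expand $Q=cP-R$ on a $K$-basis $(\omega)$ of $\overline{\mathbb Q}$, as $Q=\sum\omega Q_\omega$. Similarly write $P=\sum\omega P_\omega$. Each $Q_\omega$ is a relation between the same functions, since these have coefficients in $K$. Also $Q_\omega(\alpha,\cdot)=P_\omega$, since $\alpha\in K^n$. All the functions involved are defined at $\alpha$, so each $P_\omega$ is a relation between the values. Adjoining $1$ handles inhomogeneous relations, in particular $X_i-f_i(\alpha)$ when $f_i(\alpha)$ is algebraic.

(c) Freeness does not depend on the embedding. By $(*)$ with $d=1$ and $k$ large, each $f_i$ is defined at $\alpha$ for the second embedding. Theorem A therefore applies to both embeddings, with the same $m$. The existence of an identity (1) refers to neither of them. ∎

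## 7. Sharpness and examples

**Proposition 12.** *Assume (H). If $\alpha$ is not $T$-independent, there is an $M_T$-function $f$ with $f(\alpha)=0$ for which no identity (1) with $P=X_1$ exists.*

*Proof.* There are $\mu\ne0$ and $a\ge1$ with $\alpha_{ak}^\mu=1$ for all $k$. Choose a prime $N>\|\mu\|$ not dividing $\det T$. Put $\nu=(N,\dots,N)$, $\nu'=\nu+\mu$, and

$$f=\sum_{k\ge0}\big(z^{\nu'T^{ak}}-z^{\nu T^{ak}}\big).$$

Then $f-\sigma^af$ is a polynomial. So $f$ is an $M_T$-function defined at $\alpha$, and $f(\alpha)=0$.

Among the exponents $\nu T^k$ and $\nu'T^k$, only finitely many pairs lie within any given distance. Indeed, these exponents have norm $\asymp H_s(k)$, so the two indices in such a pair differ by a bounded amount. The difference of the pair is then $\xi T^k$, with $\xi$ in a finite set. Each such $\xi$ is nonzero, by (H) or by reduction modulo $N$, so Lemma 2 bounds $k$.

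Because of these gaps, $1,f,\dots,\sigma^{a-1}f$ are linearly independent over $E$. An identity $cf=\sum_jr_j\,\sigma^jf$ therefore forces $c=\sum_{a\mid j}r_j$. This is incompatible with $c(\alpha)=1$ and all $r_j(\alpha)=0$. ∎

**$T$-independence is not always enough.** Take $T=\operatorname{diag}(2,4)$ and $\alpha=(1/2,1/2)$ over $\mathbb C$. This point is $T$-independent but not $T$-free. The series $f=\sum_k(z_1^{2^k}-z_2^{2^k})$ is not rational, it vanishes at $\alpha$, and $f-\sigma f=z_1-z_2-z_2^2$. The last step of the preceding proof excludes (1). So condition (P) cannot simply be deleted from the known lifting theorem while keeping its hypothesis on $\alpha$.

**Two explicit consequences.** *Let $a,b$ be algebraic, with $0<|a|,|b|<1$. Each of the numbers*

$$\prod_{k\ge0}\big(1-a^{2^k}-b^{3^k}\big),\qquad\prod_{k\ge1}\big(1-a^{2^k}-a^{k2^k}\big)$$

*is transcendental unless one of its factors vanishes.*

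For the first, take $Tz=(z_1^2,z_2^3)$ and $\alpha=(a,b)$. For the second, take $Tz=(z_1^2,z_1^2z_2^2)$ and $\alpha=(a^2,a^2)$, so that $\alpha_{k-1}=(a^{2^k},a^{k2^k})$. Neither matrix satisfies (P). Taking absolute values shows that both points are $T$-independent, so they are $T$-free by case 1 of the introduction.

In both cases $f=\prod_{k\ge0}\sigma^k(1-z_1-z_2)$ is an $M_T$-function. It is not rational, because $f(z_1,0)=\prod_k(1-z_1^{2^k})$ is the Thue–Morse series. Theorem B, applied to $1$ and $f$, shows that the tail $f(\alpha_k)$ of the product is transcendental for large $k$. The remaining factors are algebraic.

## References

[AF1] B. Adamczewski, C. Faverjon, *Relations algébriques entre valeurs de E-fonctions ou de M-fonctions*, arXiv:2303.05997.

[AF2] B. Adamczewski, C. Faverjon, *Mahler's method in several variables and finite automata*, arXiv:2012.08283.

[AF3] B. Adamczewski, C. Faverjon, *Linear disjointness and values of Mahler M-functions*, arXiv:2611.12396.

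[Br] E. Brechler, *Transcendence of multivariate Mahler functions and algebraic relations between their values*, arXiv:2607.24877.

[La] M. Laurent, *Équations diophantiennes exponentielles*, Invent. Math. 78 (1984), 299–327.

[Ma] D. Masser, *A vanishing theorem for power series*, Invent. Math. 67 (1982), 275–296.

[Ni] Ku. Nishioka, *Algebraic independence by Mahler's method and S-unit equations*, Compositio Math. 92 (1994), 87–110.

[SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224, Springer, 1971.
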